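\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{algorithm}[theorem]{Algorithm}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{ques}[theorem]{Question}
\newenvironment{proof}{\par\noindent$\rhd$\ }{\ $\lhd$\par\medskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Polynomial estimates in Shirshov's height theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $h(n,l)$ be the height of the set of non-$n$-divisible words in $l$
letters over the set of words of length less than $n$. Belov and Kharitonov
proved that $h(n,l)\le l\,n^{O(\log n)}$ and left open whether a polynomial
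estimate exists. We show that it does:
$$l\,n^{4-o(1)}\le h(n,l)<l\,(4n)^{182}\qquad(l\ge2,\ n\to\infty).$$
The lower bound replaces the known quadratic one. For periodic fragments with
short periods we find the exact exponent, which is $4$. The upper bound
implies polynomial estimates for the height of finitely generated PI-algebras
and for the nilpotency class of finitely generated rings with the identity
$x^n=0$. The proof combines Dilworth's theorem with an entropy estimate for a
random process on the positions of a word.
\end{abstract}

{\bf Keywords:} Shirshov's height theorem, combinatorics on words,
$n$-divisibility, Dilworth's theorem, entropy, Burnside-type problems.

\section{Introduction}

\subsection{Shirshov's height theorem}

Fix an alphabet $a_1\prec a_2\prec\dots\prec a_l$. Throughout, $l\ge2$ and
$n\ge2$. We write $u\prec v$ if the words $u$ and $v$ differ in some position
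present in both, and $u$ has the smaller letter in the first such position.
Thus a word and its proper prefix are incomparable. Subwords always consist of
consecutive letters.

\begin{definition}
A word $W$ is {\em $n$-divisible} if $W=W_0W_1\cdots W_n$ with
$W_1\succ W_2\succ\dots\succ W_n$.
\end{definition}

\begin{definition}
The {\em height} of a word $W$ is the least $h$ such that
$W=y_1^{k_1}\cdots y_h^{k_h}$ with all $|y_i|<n$. We denote by $h(n,l)$ the
supremum of the heights of the non-$n$-divisible words in $l$ letters.
\end{definition}

Shirshov's theorem \cite{Sh} says that $h(n,l)$ is finite. Its role in ring
theory comes from the following observation. Suppose that an algebra satisfies
a multilinear identity of degree $n$ in which some coefficient equals $1$.
Then every $n$-divisible word in the generators is a linear combination of
smaller words of the same length. Hence every word is a linear combination of
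non-$n$-divisible words of the same length, and $h(n,l)$ bounds the height of
the algebra.

\subsection{Estimates of the height}

Shirshov's argument gives a recursive estimate. Kolotov obtained a doubly
exponential one and Belov an exponential one; see \cite{BK} for this history.
Belov and Kharitonov \cite{BK} proved that
$$h(n,l)\le l\,n^{(12+o(1))\log_3 n}$$
(see also \cite{Kh}), and in their closing comments raised the possibility of
a polynomial estimate. We know of no later improvement of this order of
growth.

More is known about the nilpotency class of an $l$-generated algebra with the
identity $x^n=0$. It is at most $n^2$ in characteristic zero, by Razmyslov
\cite{Ra}. It is at most $(l+2)n^4$ over an infinite field of positive
characteristic, by Domokos \cite{Do}, who used results of Zubkov and of
Derksen and Makam on matrix invariants. For finite fields see \cite{LS}. These
results do not estimate $h(n,l)$.

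\subsection{The results obtained}

Our {\bf main result} is the following.

\begin{theorem}\label{t:main}
For all $n,l\ge2$ we have $h(n,l)<l\,(4n)^{182}$.
\end{theorem}

\begin{corollary}\label{c:length}
Let $d\ge2$. A word in $l$ letters of length at least $l\,d\,(4n)^{183}$ is
$n$-divisible or contains the $d$-th power of a nonempty word of length less
than $n$.
\end{corollary}

\begin{corollary}\label{c:rings}
a) Let an $l$-generated associative algebra over a commutative ring satisfy a
multilinear identity of degree $n$ with a coefficient equal to $1$. Then its
height over the words of length less than $n$ is less than $l\,(4n)^{182}$.

b) An $l$-generated associative ring with the identity $x^n=0$ is nilpotent of
class at most $l\,(4n)^{184}$.
\end{corollary}

Part b) is weaker than the estimates of Razmyslov and Domokos where those
apply. Its interest is that it holds for arbitrary rings, which is the setting
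of Zelmanov's question discussed in \cite{BK}.

\subsection{On lower bounds}

The lower bound recorded in \cite{BK,Kh} is $(l-1)n^2/4+1$. It comes from the
Gelfand--Kirillov dimension of the algebra of generic matrices. We show that
$h(n,l)$ is much larger.

\begin{theorem}\label{t:lower}
For every $\delta>0$ there is $n_0$ such that $h(n,l)\ge l\,n^{4-\delta}$ for
all $n\ge n_0$ and $l\ge2$.
\end{theorem}

We do not determine the exponent of $h(n,l)$. We do determine it for the
number of periodic fragments with short periods. Call a word $u^{n+1}v$ with
$|u|=|v|\le m$ and $u\ne v$ an {\em $m$-break}. Let $R(n,l,m)$ be the largest
number of pairwise disjoint $m$-breaks in a non-$n$-divisible word in $l$
letters.

\begin{theorem}\label{t:short}
For every $\delta>0$ there is a constant $C$ such that

a) $R(n,l,m)\le C\,l\,n^{4+\delta}m^{C}$ for all $n,l,m$;

b) $R(n,l,m)\ge l\,n^{4-\delta}$ whenever $n\ge C$ and $m\ge C\ln n$.

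\noindent In particular, if $m/\ln n\to\infty$ and $m=n^{o(1)}$, then
$R(n,l,m)=l\,n^{4+o(1)}$ uniformly in $l$.
\end{theorem}

\subsection{Methods and their sources}

The colouring of words by Dilworth chains goes back to Latyshev. Following the
chains along a time axis is the method of Belov and Kharitonov \cite{BK}. Two
further ideas are adapted from the analysis of First-Fit colouring of interval
graphs. The function $f$ of Section~\ref{s:cyc} is modelled on the density
rule in the column construction of Pemmaraju, Raman and Varadarajan
\cite{PRV}; see also \cite{NS}. The recursion of Section~\ref{s:low} is akin
to the wall constructions for that problem; see \cite{KST}.

Besides Brouwer's fixed point theorem and the basic properties of Shannon
entropy, we use two classical results.

\medskip
{\bf Dilworth's theorem} \cite{Di}. {\it A finite partially ordered set with
no antichain of more than $p$ elements can be partitioned into at most $p$
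chains.}

\medskip
{\bf The Fine--Wilf theorem} \cite{FW}. {\it A word of length at least $a+b$
with periods $a$ and $b$ has period $\gcd(a,b)$.}

\medskip
The following two consequences of the definitions and of the Fine--Wilf
theorem will be used several times.

\begin{remark}\label{r:basic}\rm
a) If $W$ contains disjoint subwords $V_1\succ\dots\succ V_n$, in this order
from left to right, then $W$ is $n$-divisible. Indeed, extend each $V_i$ up to
the beginning of the next one, and $V_n$ to the end of $W$.

b) If two subwords with periods $a$ and $b$ overlap in at least $a+b$ letters,
then their union has period $\gcd(a,b)$. Indeed, the overlap has this period
and contains a full period of each of the two subwords.
\end{remark}

Section~\ref{s:cyc} proves an estimate for sequences of cyclic words.
Section~\ref{s:height} deduces the upper bounds from it, and
Section~\ref{s:low} proves the lower bounds.

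\section{An estimate for sequences of cyclic words}\label{s:cyc}

If $u=u'u''$ and $|u'|=x<|u|$, we call $u''u'$ the {\em $x$-th shift} of $u$.

\begin{theorem}\label{t:cyc}
Let $u_1,\dots,u_N$ be words of length $m$ in $l$ letters. Suppose that for
every $x$, $0\le x<m$, the sequence of their $x$-th shifts has no
non-increasing subsequence with more than $p$ terms. Then

a) $N\le 2^{35}\,l\,p^{18}m^{162}$;

b) $N\le C\,l\,p^{4+\delta}m^{C}$ for every $\delta>0$, where $C$ depends only
on $\delta$.
\end{theorem}

\subsection{Plan of the proof of Theorem \ref{t:cyc}}

We regard the index of a word as a moment of time and write it with $r$
digits. The shifts of the words are split into increasing chains, called
colours. Within one colour the lexicographic position of a shift determines
the time, so the digits of the time can be read from the word.

For a random moment of time we run through the digits from the last to the
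first. We keep a position in the word and a colour from which the current
digit can be read. Occasionally we jump as far to the right as we can, to a
colour from which the earlier digits can be read and for which they are hard
to predict. At the end we move one more letter to the right and take the
colour $c^*$ of that position.

The jumps are arranged so that the digits retain a fixed share of their
entropy given the history of the process (Lemma~\ref{l:G}). On the other hand,
once $c^*$ is known as well, there are three cases at a step without a jump.
The digit may be confined to two values. A jump to the final position may have
been available but missed, which is rare (Lemma~\ref{l:miss}). Or the recent
digits may have been easy to predict from $c^*$, which is also rare
(Lemma~\ref{l:debt}). Since $c^*$ takes few values, $r$ must be small.

Fix an integer $q\ge2$ and real numbers $\eps,\theta\in(0,1)$. In this section
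$\log$, entropy $H$ and mutual information $I$ are taken to base $q$. Put
\begin{equation}\label{e:kappa}
\kappa=(1-\eps)\bigl(\theta-\eps(1-\theta)-\log3\bigr)
-\frac{\theta}{1-\theta}\log2 .
\end{equation}

\subsection{Application of Dilworth's theorem}

We may assume $N\ge ql$, since otherwise both estimates will be trivial for
our choices of $q$. Define $r\ge1$ by $q^r\le\lfloor N/l\rfloor<q^{r+1}$. Then
$N<l\,q^{r+1}$.

For each $x$, Dilworth's theorem splits the sequence of $x$-th shifts into at
most $p$ strictly increasing subsequences. This gives at most $mp$ chains, and
along each of them the first letter changes at most $l-1$ times. Take $l$
disjoint intervals of $q^r$ consecutive indices. Inside one of them there are
at most $mp$ such changes in total. Keep only the words with indices in this
interval, and cut the chains at the changes. We obtain at most
$$P=2mp$$
strictly increasing chains, each with a constant first letter. We call them
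{\em colours} and number them.

Relabel the remaining words, in order, as $u_t$, where $t=(z_1,\dots,z_r)$
runs through $\{0,\dots,q-1\}^r$ lexicographically. Put
$t_k=(z_1,\dots,z_k)$, so that $t_0$ is empty and $t_r=t$. Let $\sigma$ delete
the first letter of an infinite word. For $x\ge0$ put
$\omega(t,x)=\sigma^x(u_tu_tu_t\cdots)$, and let $c(t,x)$ be the colour of the
$(x\bmod m)$-th shift of $u_t$.

Let $c$ be a colour and $w$ a string of at most $r$ digits. Consider the
members of the chain $c$ whose index $t$ begins with $w$. Let $\Lambda(c,w)$
be the set of all infinite words whose prefix of length $m$ lies between the
first and the last of these members, inclusive. If there are no such members,
put $\Lambda(c,w)=\varnothing$. The following properties are immediate.

\begin{enumerate}
\item[(L1)] The set $\Lambda(c,w)$ is convex in the lexicographic order, and
$\Lambda(c,wz)\subseteq\Lambda(c,w)$ for every digit $z$. Also
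$\omega(t,x)\in\Lambda(c(t,x),t_k)$ for all $k$.
\item[(L2)] If $z<z'$, then every word of $\Lambda(c,wz)$ is smaller than
every word of $\Lambda(c,wz')$.
\item[(L3)] If $\Lambda(c,w)\ne\varnothing$, then the length $\lambda(c,w)$ of
the longest common prefix of its words satisfies $1\le\lambda(c,w)\le m$.
\end{enumerate}

\subsection{The process on positions}

\begin{definition}
A {\em predictor} $\nu$ assigns a probability distribution
$\nu(\,\cdot\mid c,w)$ on the digits to every colour $c$ and every string $w$
of fewer than $r$ digits. Given $\nu$, put $f(c,w)=0$ for empty $w$, and
\begin{align*}
a(c,wz)&=\min\{1,\,-\log\nu(z\mid c,w)\},\\
f(c,wz)&=\max\{0,\,f(c,w)+\theta-a(c,wz)\}.
\end{align*}
\end{definition}

Informally, $a$ measures how surprising a digit is, and $f$ is large when the
recent digits have had average surprise below $\theta$. We have $0\le a\le1$
and
\begin{equation}\label{e:kraft}
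\sum_z q^{-a(c,wz)}\le\sum_z\bigl(q^{-1}+\nu(z\mid c,w)\bigr)=2 .
\end{equation}

Fix $\gamma>0$, which will later tend to zero. Take the following independent
random variables:
\begin{itemize}
\item $t=(z_1,\dots,z_r)$, uniform on $\{0,\dots,q-1\}^r$;
\item $\xi_1,\dots,\xi_r$, equal to $1$ with probability $\eps$ and to $0$
otherwise;
\item $\tau_1,\dots,\tau_r$, uniform on $[1-\theta,\,1-\theta+\gamma]$;
\item $\zeta_0,\dots,\zeta_{m-1}$, uniform on $[0,\gamma]$.
\end{itemize}
The $\tau_k$ and $\zeta_x$ serve only to make the process depend continuously
on $\nu$.

\begin{algorithm}\label{a:proc}\rm\ 
\begin{description}
\item[Start.] Let $x_r$ be the position $x\in\{0,\dots,m-1\}$ that minimizes
$f(c(t,x),t)+\zeta_x$. Put $c_r=c(t,x_r)$.

\item[Step $k$, for $k=r,r-1,\dots,1$.] A {\em jump} at this step is a pair
$(s,c)$, consisting of an integer and a colour, such that
$$1\le s\le\lambda(c_k,t_k),\qquad
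\sigma^s\Lambda(c_k,t_k)\subseteq\Lambda(c,t_{k-1}).$$
Suppose that $\xi_k=1$ and that there are jumps with
$f(c,t_{k-1})\le\tau_k$. Among these take the one with the largest $s$ and,
for that $s$, the least $c$. Put $(s_k,c_{k-1})=(s,c)$. In all other cases put
$(s_k,c_{k-1})=(0,c_k)$. Set $x_{k-1}=x_k+s_k$.

\item[End.] Put $x^*=x_0+1$ and $c^*=c(t,x^*)$.
\end{description}
\end{algorithm}

The colour $c_k$ need not equal $c(t,x_k)$. What matters is that step $k$ is
determined by $c_k$, $t_k$, $\xi_k$, $\tau_k$ alone. The choice of $x_r$ gives
\begin{equation}\label{e:top}
f(c_r,t)\le f(c^*,t)+\gamma .
\end{equation}

\begin{lemma}\label{l:geom}
For all $k$ we have $\omega(t,x_k)\in\Lambda(c_k,t_k)$; in particular,
$\lambda(c_k,t_k)$ is defined. Moreover $x_r<x^*\le x_r+m$, and if $\xi_k=0$,
then
$$1\le x^*-x_k\le\lambda(c_k,t_{k-1}).$$
\end{lemma}

\begin{proof}
At every step, with or without a jump, we have $s_k\le\lambda(c_k,t_k)$ and
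$\sigma^{s_k}\Lambda(c_k,t_k)\subseteq\Lambda(c_{k-1},t_{k-1})$. The first
claim follows by descending induction on $k$. It also follows that the words
of $\Lambda(c_k,t_k)$ share their first $s_k+\lambda(c_{k-1},t_{k-1})$
letters. Hence the numbers $e_k=x_k+\lambda(c_k,t_k)$ satisfy
$e_{k-1}\le e_k$. By (L3),
$$x_k<x^*\le e_0\le e_{k-1}\le e_r\le x_r+m\qquad(1\le k\le r).$$
If $\xi_k=0$, then $e_{k-1}=x_k+\lambda(c_k,t_{k-1})$.
\end{proof}

The choices made by the process may carry information about $t$. We therefore
need a predictor that is correct for the process which it itself defines.

\begin{lemma}\label{l:fix}
There is a predictor $\nu$ such that
$$\Prob(z_k=z\mid c_k=c,\ t_{k-1}=w)=\nu(z\mid c,w)$$
whenever the condition has positive probability.
\end{lemma}

\begin{proof}
The predictors form a product of finitely many simplices. For $w$ of length
$k-1$ put
$$\pi_\nu(c,w,z)=\Prob(c_k=c,\ t_k=wz),\qquad
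\pi_\nu(c,w)=\sum_z\pi_\nu(c,w,z).$$
The functions $a$ and $f$ are continuous in $\nu$. The process depends on
$\nu$ only through finitely many comparisons, either of a value of $f$ with
some $\tau_k$, or of two values $f+\zeta_x$ with different $x$. For a given
$\nu$ there is almost surely no tie in these comparisons, and then the outcome
is the same for all nearby predictors. By dominated convergence, $\pi_\nu$ is
continuous in $\nu$. So
$$\nu'(z\mid c,w)=\bigl(1-\pi_\nu(c,w)\bigr)\,\nu(z\mid c,w)+\pi_\nu(c,w,z)$$
defines a continuous map $\nu\mapsto\nu'$ from the set of predictors to
itself. By Brouwer's theorem it has a fixed point, which has the required
property.
\end{proof}

From now on $\nu$ is this predictor.

\subsection{Entropy estimates}

For $1\le k\le r$ consider the finitely valued random variable
$$K_k=(t_{k-1};\ c_0,\dots,c_k;\ s_1,\dots,s_k;\ \xi_1,\dots,\xi_k),$$
and put
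$$G_k=(1-\eps)\,H(z_k\mid K_k,\ \xi_k=0),\qquad
G_k^*=(1-\eps)\,H(z_k\mid K_k,\ c^*,\ \xi_k=0).$$
These entropies are computed under the law conditioned on the event
$\xi_k=0$.

\begin{lemma}\label{l:chain}
$\sum_k(G_k-G_k^*)\le\log P$.
\end{lemma}

\begin{proof}
Since $\xi_k$ is a part of $K_k$, and mutual information given $\xi_k=1$ is
nonnegative, we have
$$G_k-G_k^*\le I(c^*;z_k\mid K_k)=H(c^*\mid K_k)-H(c^*\mid K_k,z_k).$$
For $k<r$ the variable $K_{k+1}$ determines $(K_k,z_k)$, so
$H(c^*\mid K_k,z_k)\ge H(c^*\mid K_{k+1})$. The sum therefore telescopes and
is at most $H(c^*)\le\log P$.
\end{proof}

\begin{lemma}\label{l:G}
$\sum_kG_k\ge(1-\eps)\bigl(\theta-\eps(1-\theta)\bigr)r-\gamma r-\E f(c_r,t)$.
\end{lemma}

\begin{proof}
On the event $\xi_k=0$ we have $s_k=0$ and $c_{k-1}=c_k$. On this event $K_k$
is thus a function of $(c_k,t_{k-1})$ and of the variables $\xi_j,\tau_j$ with
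$j<k$. These variables and $\xi_k$ are jointly independent of $(c_k,t)$. Using
Lemma~\ref{l:fix}, we get
$$H(z_k\mid K_k,\ \xi_k=0)=H(z_k\mid c_k,t_{k-1})
=\E\bigl[-\log\nu(z_k\mid c_k,t_{k-1})\bigr]\ge\E\,a(c_k,t_k).$$
The definition of $f$ gives
$$a(c_k,t_k)\ge\theta+f(c_k,t_{k-1})-f(c_k,t_k).$$
Furthermore,
$$f(c_k,t_{k-1})\ge f(c_{k-1},t_{k-1})-\xi_k\tau_k .$$
Indeed, without a jump $c_{k-1}=c_k$, and with a jump the right-hand side is
at most zero. Adding these inequalities over $k$, we obtain
$$\sum_ka(c_k,t_k)\ge\theta r-f(c_r,t)-\sum_k\xi_k\tau_k .$$
It remains to take expectations, use $\E\,\xi_k\tau_k\le\eps(1-\theta)+\gamma$,
and multiply by $1-\eps$.
\end{proof}

\begin{definition}
A position $y$ is {\em accessible} at step $k$ if $(y-x_k,\,c(t,y))$ is a jump
at this step and $f(c(t,y),t_{k-1})\le1-\theta$. Let $D$ be the number of
steps at which $x^*$ is accessible. Let $F$ be the sum of $a(c^*,t_k)$ over
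those $k$ for which $f(c^*,t_{k-1})>1-\theta$.
\end{definition}

\begin{lemma}[Main]\label{l:main}
$\sum_kG_k^*\le(1-\eps)\,r\log3+\E D+\E F$.
\end{lemma}

\begin{proof}
We use Gibbs' inequality in the following form: if
$\sum_zq^{-\ell(z)}\le3$, then any random digit $z$ satisfies
$H(z)\le\log3+\E\,\ell(z)$. Fix $k$, and condition on values of $K_k$ and
$c^*$ with $\xi_k=0$. Then $c_k$, $t_{k-1}$ and
$$s=x^*-x_k=1+s_1+\dots+s_k$$
are fixed. We choose $\ell$ in one of two ways.

If $f(c^*,t_{k-1})>1-\theta$, put $\ell(z)=a(c^*,t_{k-1}z)$. This is allowed
by (\ref{e:kraft}), and $\ell(z_k)$ is the contribution of step $k$ to $F$.

Suppose that $f(c^*,t_{k-1})\le1-\theta$. Put
$$A_z=\sigma^s\Lambda(c_k,t_{k-1}z),\qquad B=\Lambda(c^*,t_{k-1}).$$
By Lemma~\ref{l:geom}, $s\le\lambda(c_k,t_{k-1})$, so here $\sigma^s$ deletes
a prefix common to all the words concerned. By (L2), every word of $A_z$ is
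therefore smaller than every word of $A_{z'}$ when $z<z'$. Since $B$ is
convex, at most two of the sets $A_z$ meet $B$ without being contained in it.
Put $\ell(z)=0$ for these digits and $\ell(z)=1$ for the others. Then
$\sum_zq^{-\ell(z)}\le3$.

The word $\omega(t,x^*)$ belongs to $A_{z_k}\cap B$. So $\ell(z_k)=1$ implies
$A_{z_k}\subseteq B$. As
$1\le s\le\lambda(c_k,t_{k-1})\le\lambda(c_k,t_k)$, the pair $(s,c^*)$ is then
a jump, and $x^*$ is accessible at step $k$. Thus $\ell(z_k)$ is at most the
contribution of step $k$ to $D$.

Now average over the conditioning, multiply by $\Prob(\xi_k=0)=1-\eps$, and
sum over $k$. The contributions to $D$ and $F$ on the events $\xi_k=1$ are
nonnegative, so the lemma follows.
\end{proof}

\begin{lemma}\label{l:miss}
$\E D\le\ln m\big/\ln\frac1{1-\eps}$.
\end{lemma}

\begin{proof}
Condition on $t$ and the $\zeta_x$, which fixes $x_r$. For
$x_r<y\le x_r+m$ let $M_y$ be the product of the numbers
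$(1-\xi_k)/(1-\eps)$ over all steps $k$ at which $y$ is accessible. Whether
$y$ is accessible at step $k$ is decided by the $\xi_j,\tau_j$ with $j>k$.
Taking expectations successively over steps $1,2,\dots,r$ gives $\E M_y=1$.

If $y$ is accessible at step $k$ and $\xi_k=1$, then $x_{k-1}\ge y$, because
the longest permitted jump is taken. In that case $x^*>y$. Consequently
$\xi_k=0$ at every step at which $x^*$ is accessible, and
$$(1-\eps)^{-D}=M_{x^*}\le\sum_yM_y .$$
So $\E(1-\eps)^{-D}\le m$, and Jensen's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{l:debt}
$\E F\le\frac{\theta}{1-\theta}(\log P+r\log2)-\E f(c^*,t)$.
\end{lemma}

\begin{proof}
Write $a_k=a(c^*,t_k)$ and $f_k=f(c^*,t_k)$. If $f_{k-1}>1-\theta$, then
$f_k=f_{k-1}+\theta-a_k$, that is,
$$(1-\theta)a_k=\theta(1-a_k)+f_{k-1}-f_k .$$
For the other $k$ we have
$f_k-f_{k-1}\le\max\{0,\theta-a_k\}\le\theta(1-a_k)$, that is,
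$$0\le\theta(1-a_k)+f_{k-1}-f_k .$$
Summing over all $k$ and using $f_r\ge0$, we get
$$F\le\frac{\theta}{1-\theta}\sum_k(1-a_k)-f_r .$$
Since $t$ is uniform, (\ref{e:kraft}) gives
$$\E\,q^{\sum_k(1-a_k)}\le\sum_c\ \sum_t\ \prod_kq^{-a(c,t_k)}\le P\,2^r .$$
By Jensen's inequality, $\E\sum_k(1-a_k)\le\log P+r\log2$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:cyc}}

Combining Lemmas \ref{l:chain}, \ref{l:G}, \ref{l:main}, \ref{l:miss} and
\ref{l:debt} with (\ref{e:kappa}) and (\ref{e:top}), we obtain
$$\kappa r\le\frac{\log P}{1-\theta}+\frac{\ln m}{\ln\frac1{1-\eps}}
+\gamma(r+1).$$
Only the last term depends on $\gamma$, so it may be dropped. If $\kappa>0$,
it follows that
\begin{equation}\label{e:final}
N<l\,q^{r+1}\le l\,q\,(2mp)^{\alpha}m^{\beta},\qquad
\alpha=\frac1{\kappa(1-\theta)},\quad
\beta=\frac{\ln q}{\kappa\ln\frac1{1-\eps}} .
\end{equation}

For a) take $\theta=3/4$, $\eps=3/10$ and $q=2^{17}$. Then
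$$\kappa=0.7\Bigl(0.675-\frac{\log_23}{17}\Bigr)-\frac3{17}>0.23 .$$
Hence $\alpha<18$ and $\beta<11.79/(0.23\cdot0.356)<144$, and (\ref{e:final})
gives $N\le2^{35}l\,p^{18}m^{162}$.

For b) take $\theta=1/2$. As $\eps\to0$ and $q\to\infty$ we have
$\kappa\to1/2$ and $\alpha\to4$. Choose $\eps$ and $q$, depending only on
$\delta$, so that $\kappa>0$ and $\alpha\le4+\delta$, and apply
(\ref{e:final}). {\bf Theorem~\ref{t:cyc}} is proved.

\section{Upper estimates of the height}\label{s:height}

\subsection{Distinct and repeated subwords}

We first bound the number of distinct subwords of a given length, and then the
number of repetitions of a subword without a short period.

\begin{lemma}\label{l:distinct}
A non-$n$-divisible word contains at most $2^{35}l\,n^{19}m^{162}$ subwords of
length $m$ that are pairwise disjoint and pairwise distinct.
\end{lemma}

\begin{proof}
List such subwords from left to right. By Remark~\ref{r:basic}\,a), no $n$ of
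them decrease. By Dilworth's theorem, at least a $1/(n-1)$ share of them form
a strictly increasing sequence $u_1\prec\dots\prec u_N$.

Fix $x$ and write $u_i=u_i'u_i''$ with $|u_i'|=x$. Suppose that $i<j$ and
$u_i''u_i'\succeq u_j''u_j'$. If $u_i''=u_j''$, then $u_i'\succeq u_j'$ and
so $u_i\succeq u_j$, which is false. Hence $u_i''\succ u_j''$. A
non-increasing sequence of $n$ of the $x$-th shifts would therefore give $n$
disjoint decreasing subwords, which is impossible. Apply
Theorem~\ref{t:cyc}\,a) with $p=n-1$.
\end{proof}

The next lemma is a variant of the lemma on identical subwords in
\cite[Section 2]{BK}.

\begin{lemma}\label{l:repeat}
Let $V=V'V''$, where $|V'|=n$ and $V''$ has no period less than $n$. Then a
non-$n$-divisible word contains fewer than $n$ disjoint occurrences of $V$.
\end{lemma}

\begin{proof}
Consider the $n$ suffixes of $V$ that begin in $V'$. If one were a prefix of
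another, the longer one would have a period less than $n$, and so would $V''$.
Hence these suffixes are pairwise comparable. Given $n$ disjoint occurrences
of $V$, take the $i$-th largest suffix in the $i$-th occurrence, and apply
Remark~\ref{r:basic}\,a).
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:main} and its
corollaries}

Let $W$ be a non-$n$-divisible word. Write $W=B_1\cdots B_sB'$ with $|B_i|=n$
and $|B'|<n$. We may assume $s\ge2$. Call an index $i\le s-2$ {\em regular} if
$B_iB_{i+1}B_{i+2}$ has a period less than $n$. Let $E$ be the number of
irregular indices $i\le s-2$.

Some residue class modulo $4$ contains at least $(E-1)/4$ irregular indices
$i\ge2$. The corresponding subwords $B_{i-1}B_iB_{i+1}B_{i+2}$ are disjoint
and have length $4n$. By Lemma~\ref{l:repeat}, each word occurs among them
fewer than $n$ times. Lemma~\ref{l:distinct} now gives
$$E\le1+2^{37}l\,n^{20}(4n)^{162}=1+\tfrac18\,l\,(4n)^{182}.$$

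The regular indices form at most $E+1$ maximal intervals. Let $[i,j]$ be one
of them. Consecutive triples of blocks overlap in $2n$ letters, so by
Remark~\ref{r:basic}\,b) and induction, $B_i\cdots B_j$ has a period less than
$n$. It is therefore a power of a word of length less than $n$ followed by a
shorter word, and its height is at most $2$. Each block with an irregular
index has height at most $2$, and $B_{s-1}B_sB'$ has height at most $5$. So
the height of $W$ is at most
$$2(E+1)+2E+5\le11+\tfrac12\,l\,(4n)^{182}<l\,(4n)^{182}.$$
This proves {\bf Theorem \ref{t:main}}.

A power $y^k$ with $|y|<n$ and $k<d$ has length less than $nd$, which gives
Corollary~\ref{c:length}. Corollary~\ref{c:rings}\,a) follows from the
observation in Section 1.1. For part b), linearizing $x^n=0$ gives, in any
ring, the identity $\sum_{\pi\in S_n}x_{\pi(1)}\cdots x_{\pi(n)}=0$. So every
word in the generators is an integer combination of non-$n$-divisible words of
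the same length. If this length is at least $l\,(4n)^{184}$, each of those
words contains an $n$-th power, by Corollary~\ref{c:length}, and so vanishes.

\subsection{Proof of Theorem \ref{t:short}\,a)}

Take disjoint $m$-breaks $u_i^{n+1}v_i$ in a non-$n$-divisible word, listed
from left to right. Keeping at least a $1/(2m)$ share of them, we may assume
that all $u_i$ have the same length, and that either always $v_i\succ u_i$ or
always $v_i\prec u_i$.

Suppose that for some $x$ there are $n$ of the words $u_i$ whose $x$-th shifts
are non-increasing. Renumber them $u_1,\dots,u_n$, and write $u_i=u_i'u_i''$
with $|u_i'|=x$. As in \cite[Section 4]{BK}, we vary the exponents. Put
$$V_i=u_i''u_i^{e_i}v_i,\qquad
e_i=\begin{cases}i&\text{if }v_i\succ u_i,\\
n+1-i&\text{if }v_i\prec u_i.\end{cases}$$
The word $V_i$ is a suffix of the $i$-th break and begins with the $x$-th
shift of $u_i$. If the shifts of $u_i$ and $u_{i+1}$ differ, then
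$V_i\succ V_{i+1}$. If they coincide, then $u_i=u_{i+1}$. In this case the
comparison of $V_i$ with $V_{i+1}$ is decided by $v_i\succ u_{i+1}$ in the
first case of the formula, and by $u_i\succ v_{i+1}$ in the second. So again
$V_i\succ V_{i+1}$.

This contradicts Remark~\ref{r:basic}\,a). Hence Theorem~\ref{t:cyc}\,b)
applies with $p=n-1$, and the estimate follows after enlarging $C$.

\section{Lower estimates of the height}\label{s:low}

\subsection{Plan of the proof}

We construct a pattern in $r$ variables in which, from any starting point, the
variables first appear in their natural order, apart from about $r/4$
exceptions. We substitute all possible values for the variables, in
lexicographic order. Once the values of the exceptional variables are fixed,
the words read from a given starting point increase. So the number of periodic
fragments is about the fourth power of the number of increasing chains.

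\subsection{Sorted words}

\begin{definition}
Let $V$ be a word whose letters are positive integers. A letter $j$ occurring
in $V$ is {\em early} in $V$ if some positive integer $i<j$ does not occur
before the first occurrence of $j$. The word is {\em $r$-sorted} if its set of
letters is $\{1,\dots,r\}$ and no letter is early.
\end{definition}

\begin{lemma}\label{l:seq}
For every rational $A\in(1,4)$ there are integers
$0=S_0<S_1<\dots<S_k=S_{k+1}$ such that $S_{i+1}\ge A(S_i-S_{i-1})$ for
$1\le i\le k$.
\end{lemma}

\begin{proof}
Put $S_0=0$, $S_1=1$ and $S_{i+1}=A(S_i-S_{i-1})$. Suppose that this sequence
increases strictly forever. Then the ratios $\rho_i=S_{i+1}/S_i$, $i\ge1$,
exceed $1$ and satisfy
$$\rho_{i+1}=A-A/\rho_i\le\rho_i-(2\sqrt A-A).$$
This is impossible, since $2\sqrt A>A$. Take the first $k$ with
$S_{k+1}\le S_k$, increase $S_{k+1}$ to $S_k$, and clear denominators.
\end{proof}

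\begin{lemma}\label{l:sorted}
For every rational $A\in(1,4)$ there is a constant $C_0$ with the following
property. For each $r\ge1$ there is an $r$-sorted word $Z_r$ in which every
suffix has at most $r/A+C_0$ early letters.
\end{lemma}

\begin{proof}
Take the numbers of Lemma~\ref{l:seq} and put $C_0=S_k$. For $r\le S_k$ let
$Z_r=1\,2\cdots r$. For $r>S_k$ we use induction. Let $B_i$ list the integers
of the interval $(r-S_i,\,r-S_{i-1}]$ in increasing order, let
$Y_i=Z_{r-S_{i+1}}$, and put
$$Z_r=Y_kB_k\,Y_{k-1}B_{k-1}\cdots Y_1B_1 .$$
For $i>1$ the word $Y_{i-1}$ is sorted, and its letters are exactly those
below the letters of $B_i$. The same is true of $Y_k$ and $B_k$, because
$S_{k+1}=S_k$. So new letters enter $Z_r$ in increasing order, and $Z_r$ is
$r$-sorted.

Consider a suffix that begins in $Y_i$ or at the first letter of $B_i$. A
letter whose first occurrence in this suffix lies in $Y_{i-1}$ is not early,
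as $Y_{i-1}$ is sorted. After $B_iY_{i-1}$ all letters up to $r-S_{i-1}$ have
occurred, and the remaining ones enter in increasing order. So each early
letter belongs to $B_i$ or is early in the relevant suffix of $Y_i$. The
number of early letters is at most
$$(S_i-S_{i-1})+\frac{r-S_{i+1}}A+C_0\le\frac rA+C_0 .$$

Now consider a suffix that begins at a later letter of $B_i$. Letters first
occurring in the sorted words $Y_{i-1}$ and $Y_{i-2}$ are not early. After
$B_{i-1}Y_{i-2}$ all letters up to $r-S_{i-2}$ have occurred, and the
remaining ones enter in increasing order. (Words with index less than $1$ are
absent.) So each early letter belongs to $B_i$ or $B_{i-1}$, and there are at
most $S_k=C_0$ of them.
\end{proof}

\subsection{Construction of a non-divisible word}

Let $Z$ be an $r$-sorted word in which every suffix has at most $g$ early
letters. Fix $s\ge1$ and put $M=s|Z|$. For
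$t=(z_1,\dots,z_r)\in\{0,\dots,2^s-1\}^r$ let $u_t$ be the binary word of
length $M$ obtained from $Z$ by replacing each letter $i$ with the $s$-digit
binary expansion of $z_i$. The words $u_t$ are distinct. Put
$$U=\prod_tu_t^{\,n+2},$$
where $t$ increases lexicographically. We call $u_t^{n+2}$ the {\em row} $t$.

\begin{lemma}\label{l:U}
If $U$ is $n'$-divisible, then $n'\le3M(r+1)\,2^{s(g+1)}$.
\end{lemma}

\begin{proof}
Let $U=W_0W_1\cdots W_{n'}$ with $W_1\succ\dots\succ W_{n'}$. Discard those of
$W_1,\dots,W_{n'}$ that begin in the last $M$ letters of $U$; there are at
most $M$ of them. Each remaining subword begins in a copy of some $u_t$. This
copy is followed by $u_{t^+}$, where $t^+$ is either $t$ or the successor of
$t$. Define the {\em type} of the subword by the following data.

\begin{itemize}
\item The position $x$ in $u_t$ at which it begins. This position comes from a
certain letter of $Z$. Let $V$ be the suffix of $Z$ beginning with that
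letter, and let $E_x$ consist of that letter and the early letters of $V$.
\item The number $j$ of the coordinate that is increased in passing from $t$
to $t^+$, with $j=0$ if $t^+=t$.
\item The values $z_i$ for $i\in E_x$.
\end{itemize}
There are at most $M(r+1)2^{s(g+1)}$ types. It suffices to show that each type
occurs at most twice.

Suppose that two subwords of the same type begin in rows $t<t'$. Let $X$ and
$X'$ be the subwords of $U$ of length $M$ that begin at the same places. Since
the $W_i$ decrease, $X\succeq X'$. Let $i$ be the first coordinate in which
$t$ and $t'$ differ. Then $i\notin E_x$. If $j>0$, then $i\le j$, since all
coordinates after the $j$-th equal $2^s-1$ in both $t$ and $t'$. So in every
case $t^+$ and $(t')^+$ also first differ in coordinate $i$, and $t^+$ is
smaller there.

Look at the first occurrence of $i$ in $VZ$. It lies among the first $|Z|$
letters and is not the first of them, so its binary expansion lies wholly
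within $X$, and likewise within $X'$. A letter preceding it in the part $V$ is
either smaller than $i$ or early in $V$. A letter preceding it in the part $Z$
is smaller than $i$, because $Z$ is sorted. Thus $X$ and $X'$ agree up to this
expansion, and $X\prec X'$. This is a contradiction.

So all subwords of one type begin in the same row, at the same position modulo
$M$. If there were three, the first two would lie inside that row. They would
be prefixes of the same periodic word, and hence incomparable, which is again
a contradiction.
\end{proof}

\subsection{Completion of the proofs of Theorems \ref{t:lower} and
\ref{t:short}\,b)}

By Lemma~\ref{l:sorted}, with $A$ close to $4$ and $r$ large, we can fix $Z$,
$r$ and $g$, depending only on $\delta$, so that $r/(g+1)>4-\delta$. For large
$n$ let $s$ be the largest integer with
$$3s|Z|(r+1)\,2^{s(g+1)}<n-1 .$$
Then $M=O(\ln n)$, and $2^{s(g+1)}$ is at least a constant multiple of
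$n/\ln n$. Hence $2^{sr}\ge9n^{4-\delta}$ for large $n$. By Lemma~\ref{l:U},
the word $U$ is not $(n-1)$-divisible.

Let $U_i$ be a copy of $U$ in the letters $a_{2i-1}\prec a_{2i}$, and put
$W=U_1U_2\cdots U_{\lfloor l/2\rfloor}$. In an $n$-division of $W$ the first
letters of the $n$ decreasing subwords are non-increasing, so all these
subwords begin in the same $U_i$. The first $n-1$ of them then lie in $U_i$,
which is impossible. So $W$ is not $n$-divisible. It consists of
$$T=\lfloor l/2\rfloor\,2^{sr}\ge3\,l\,n^{4-\delta}$$
rows, which are powers of distinct words of length $M$.

The last $n+1$ periods of a row and the first period of the next row form an
$M$-break. These $T-1$ breaks are disjoint, which proves
{\bf Theorem \ref{t:short}\,b)}.

Finally, suppose that a subword $y^k$ of $W$ with $|y|<n$ contains two
consecutive rows. A row has period $M$ and length greater than $M+n$. By
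Remark~\ref{r:basic}\,b), the word $y^k$ then has period $M$, so the two rows
are equal, which is false. Hence every such power meets at most three rows,
and the height of $W$ is at least $T/3\ge l\,n^{4-\delta}$. This proves
{\bf Theorem \ref{t:lower}}.

\section{Comments}

The exponent $4$ arises in the two directions for related reasons. In
(\ref{e:final}) it is the minimum of $1/(\theta(1-\theta))$. In
Lemma~\ref{l:seq} it is the value of $A$ at which the roots of $X^2-AX+A$
become real. Theorem~\ref{t:short}\,b) and the argument of Section 3.3 show
that the exponent $4$ in Theorem~\ref{t:cyc}\,b) cannot be lowered.

The exponent $182$ can certainly be reduced. Most of it comes from
Lemma~\ref{l:miss}. A jump costs the entropy of a whole digit, so jumps must
be rare, and the missed jumps are paid for by a power of $m$. This loss is
negligible for $m=n^{o(1)}$, but not for $m$ of order $n$, and we have not
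been able to remove it. We expect the answer to the following question to be
positive.

\begin{ques}
Is it true that $h(n,l)=l\,n^{4+o(1)}$ as $n\to\infty$?
\end{ques}

Theorem~\ref{t:lower} concerns words, and gives no new lower bound for the
height of a PI-algebra. It does show that an estimate of order $l\,n^2$ for
algebras, which the example of generic matrices would allow, cannot follow
from non-$n$-divisibility alone.

\end{document}
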